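# Closed mean curvature flows with prescribed singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonflat properly embedded shrinker in $\mathbb R^{n+1}$ whose curvature grows sublinearly is a tangent flow of a Brakke flow starting from a smooth closed embedded hypersurface. No assumption is made on the topology or the shape of its ends. This follows from a local-to-global principle: a local or formal singularity satisfying a weak regularity bound is reproduced by a closed flow to any finite order. In particular, asymptotic expansions of arbitrary finite length can be prescribed. We also show that the product of a closed or asymptotically conical shrinker with $\mathbb R^k$ models an *isolated* Type I first singularity in every Riemannian manifold.

## 1. Introduction

A family of hypersurfaces $M(t)\subset\mathbb R^{n+1}$ is a mean curvature flow if its normal velocity is $\vec H$. By Huisken's monotonicity formula [Hu90], its singularities are modeled on shrinkers, that is, on solutions of
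$$\vec H+\frac{x^\perp}{2}=0 .$$
We say that $(0,0)$ is *modeled on* a smooth shrinker $\Sigma$ if the rescaled flow $M_\tau=e^{\tau/2}M(-e^{-\tau})$ converges to $\Sigma$ locally smoothly with multiplicity one. This paper concerns the converse question: does the closedness of the initial hypersurface restrict the shrinker, or the way in which it is approached?

Following Stolarski's work on Ricci flow [Sto], Lee and Zhao [LZ24] realized every asymptotically conical shrinker by a closed flow. Chen, Lee, Sun and Zhao [CLSZ] treated closed and asymptotically conical shrinkers in Riemannian manifolds, and their products with $\mathbb R^k$ in Euclidean space. For the first two classes they also prescribed the leading term of the convergence when its rate is less than $1/2$, and proposed this as a step towards higher-order asymptotics. These constructions depend on knowing the ends of $\Sigma$, and for $n\ge3$ there is no classification of ends.

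Our first result replaces this knowledge by a growth condition. Let
$$L=\Delta_\Sigma-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12 .$$

**Theorem 1.1.** *Let $\Sigma^n\subset\mathbb R^{n+1}$ be a nonflat smooth properly embedded shrinker with*
$$|A|(x)=o(|x|)\quad\text{as }|x|\to\infty. \tag{1.1}$$
*Then there are a smooth closed embedded hypersurface $M_0$ and a unit-regular integral Brakke flow starting from $M_0$ with a singularity modeled on $\Sigma$.*

*Moreover, let $D$ be the number of nonpositive eigenvalues of $-L$. There is a nonempty $C^2$-open set of continuous $D$-parameter families of closed embedded hypersurfaces, each of which contains such an $M_0$.*

The theorem covers all embedded shrinkers of bounded curvature, and hence all embedded models of Type I singularities. By [W16] these include all shrinkers of finite topology in $\mathbb R^3$. Daniels-Holgate, Hershkovits and Székelyhidi [DHS26] asked what can be said about generic finite-parameter families of flows. The second statement shows that none of these shrinkers can be avoided once there are enough parameters.

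Theorem 1.1 is the stationary case of a more general statement. For a properly embedded hypersurface $N$ and $x\in N$, the *regularity scale* $\rho_N(x)$ is the supremum of all $r$ such that $N\cap B_r(x)$ is connected and satisfies $|A|\le(100r)^{-1}$ and $|\nabla A|\le r^{-2}$. The *defect* $\mathcal E$ of a family $N_\tau$ is its normal velocity minus the normal component of $\vec H+x/2$. It vanishes exactly for rescaled mean curvature flows.

**Definition 1.2.** Let $\Sigma$ be a smooth properly embedded shrinker and $0<\lambda_*\le\infty$. A *model of order $\lambda_*$ over $\Sigma$* is a smooth family of hypersurfaces $N_\tau$, defined for large $\tau$ and properly embedded in balls $B_{\varrho(\tau)}$ with $\varrho(\tau)/\sqrt\tau\to\infty$, such that the following hold for every $K$.

1. As $\tau\to\infty$, $N_{\tau+s}\to\Sigma$ smoothly with multiplicity one, locally in $(x,s)$.
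2. $|x|\,\rho_{N_\tau}(x)\to\infty$ as $|x|\to\infty$ with $|x|\le K\sqrt\tau$.
3. $|\mathcal E|+|\nabla\mathcal E|=O(e^{-\lambda\tau})$ in $B_{K\sqrt\tau}$, for every $\lambda<\lambda_*$.

A rescaled flow converging to $\Sigma$ with regularity scale bounded below in each $B_{K\sqrt\tau}$ is a model of infinite order. It need not be complete, and it may converge arbitrarily slowly. For example, every cylindrical singularity of a unit-regular flow with finite entropy gives such a model [SX22, SWX25].

**Theorem 1.3 (Local-to-global principle).** *Let $N_\tau$ be a model of order $\lambda_*$ and let $0<\lambda<\lambda_*$. There is a unit-regular integral Brakke flow, starting from a smooth closed embedded hypersurface at a time $-e^{-\tau_0}$, with the following property. For all $\tau\ge\tau_0$, its rescaled flow is, in $B_{4\sqrt{\lambda\tau}}$, the multiplicity-one normal graph over $N_\tau$ of a smooth function $v$ with*
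$$|v|\le Ce^{-\lambda\tau+|x|^2/32}. \tag{1.2}$$

Truncated formal solutions are also models, so the theorem prescribes asymptotics. Let $\mathcal G$ be the additive semigroup generated by the positive eigenvalues of $-L$. For each positive eigenvalue $\gamma$, choose $\varphi_\gamma\in\ker(L+\gamma)$. In Section 6 we show that these data determine a formal solution
$$\sum_{\gamma\in\mathcal G}e^{-\gamma\tau}P_\gamma(\cdot,\tau) \tag{1.3}$$
of the graph equation over $\Sigma$. Here $P_\gamma$ is polynomial in $\tau$, and the projection of $P_\gamma(\cdot,0)$ to $\ker(L+\gamma)$ is $\varphi_\gamma$.

**Theorem 1.4 (Prescribed higher-order asymptotics).** *Let $\Sigma$ be as in Theorem 1.1. For every choice of the $\varphi_\gamma$ and every $m>0$, there is a flow as in Theorem 1.1 whose graph function over $\Sigma$ equals*
$$\sum_{\gamma\le m}e^{-\gamma\tau}P_\gamma+o(e^{-m\tau})$$
*locally uniformly. If $\Sigma$ is closed or asymptotically conical, the flow can be taken smooth up to the singular time.*

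The product singularities of [CLSZ] are obtained by rotation. They fill a whole sphere, and their construction needs a symmetric ambient space. Our last result shows that neither feature is necessary.

**Theorem 1.5 (Isolated product singularities).** *Let $\Sigma^n=\Sigma_0\times\mathbb R^k$ with $k\ge1$, where $\Sigma_0$ is a nonflat embedded shrinker that is closed or smoothly asymptotically conical. Let $q$ be a point of a smooth Riemannian manifold $(Z^{n+1},g)$. Then there is a smooth mean curvature flow of closed embedded hypersurfaces in $Z$, defined on $[0,T)$, such that:*

- *$|A|^2\le C/(T-t)$;*
- *$q$ is the only singular point at time $T$;*
- *in normal coordinates at $q$, the singularity is modeled on $\Sigma$.*

For round necks in Euclidean space, singularities with the profile we use were constructed by Angenent and Velázquez [AV97]. For other results on prescribing singular sets, see [Ch26, Ts26].

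These results do not settle the realization problem completely. They do not cover singular shrinkers, or smooth ones violating (1.1). Also, in Theorems 1.1 and 1.3 the flow may have earlier singularities, and we do not claim that it is the only weak flow from $M_0$.

### 1.1. Proof ideas

As in [V94, AV97, Sto, LZ24, CLSZ], we select finitely many parameters in the initial data by a topological box argument. Those works keep the entire hypersurface under control. We control it only in a ball of radius $\sqrt{24\lambda\tau}$, and let it become singular elsewhere.

Two observations make this possible. First, a disturbance entering at the boundary of this ball is confined to a layer of width comparable to $1/|x|$. Under (1.1), the dilation carries this layer out of the ball within the time allowed by pseudolocality. The use of the dilation to regain graphical radius is familiar from [CM15, CS21].

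Second, weak flows need not depend continuously on their initial data, but their Allen–Cahn approximations do. We measure the low modes by volume integrals at integer times. These make sense for the approximations, so we can apply Brouwer's theorem before passing to the limit.

For Theorem 1.5 we delay the singular time of the cross-section over $y\in\mathbb R^k$ by $|y|^4$. The instability of $\Sigma_0$ amplifies errors by a fixed power of the scale. We overcome this by prescribing the singularity to a much higher order.

Section 2 contains preliminaries. Sections 3 and 4 give the barriers and the estimates inside the box. Theorems 1.1 and 1.3 are proved in Section 5, Theorem 1.4 in Section 6, and Theorem 1.5 in Section 7. Appendix A bounds the distance between the sheets of a shrinker from below.

## 2. Preliminary

### 2.1. Shrinkers and linearization

Let $\Sigma$ be a properly embedded shrinker satisfying (1.1). The limit of any model has this property, by Definition 1.2(2). Interior estimates [EH91] for $\sqrt{-t}\,\Sigma$ give $|\nabla^jA|=o(|x|^{j+1})$. The following lemma is proved in Appendix A.

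**Lemma 2.1.** *We have $|x|\rho_\Sigma(x)\to\infty$ as $|x|\to\infty$. Hence $N_\tau\equiv\Sigma$ is a model of infinite order.*

In particular, $\Sigma$ has a tubular neighborhood of width $c/(1+|x|)$, and it has polynomial area growth.

Let $L^2_W$ and $H^1_W$ be the spaces with weight $e^{-|x|^2/4}$. Let $\mathcal S(\Sigma)$ be the algebra of smooth functions which, together with each of their derivatives, are $O(e^{\beta|x|^2})$ for every $\beta>0$.

**Lemma 2.2.** *The operator $-L$ is bounded below on $L^2_W$ and has discrete spectrum. Its eigenfunctions lie in $\mathcal S(\Sigma)$. For every $c\in\mathbb R$, the operator $\partial_\tau-L-c$ maps the polynomial ring $\mathcal S(\Sigma)[\tau]$ onto itself, with kernel $\ker(L+c)$.*

*Proof.* Put $\mathcal L=\Delta-\frac12\langle x,\nabla\cdot\rangle$. The identity $\mathcal L|x|^2=2n-|x|^2$ gives the weighted inequality
$$\int|x|^2f^2\le16\int|\nabla f|^2+4n\int f^2 .$$
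Thus $H^1_W\subset L^2_W$ is compact. By (1.1), also $\int|A|^2f^2\le\frac12\int|\nabla f|^2+C\int f^2$. This proves the first statement. It also follows that the quadratic form of $-L-c$ is positive on functions supported outside a large ball.

Suppose $f\in H^1_W$ and $(L+c)f\in\mathcal S(\Sigma)$. For $0<\beta\le1/16$, the function $\psi=e^{\beta|x|^2}$ lies in $H^1_W$ and satisfies $(L+c)\psi\le-\psi$ outside a large ball. Testing there with $(\pm f-C\psi)_+$ gives $|f|\le C\psi$ for large $C$. Elliptic estimates at scale $1/(1+|x|)$ then give $f\in\mathcal S(\Sigma)$.

Finally, a right inverse of $\partial_\tau-L-c$ is given by integration in $\tau$ on $\ker(L+c)$, and by the finite sum $-\sum_j(L+c)^{-j-1}\partial_\tau^j$ on its orthogonal complement. The same splitting identifies the kernel. ∎

### 2.2. Graphs over a model

Let $N_\tau$ bound the region $U_\tau$, with outer unit normal $\nu$. Parametrize $N_\tau$ so that
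$$\partial_\tau x=\tfrac12x+W\nu,\qquad W=\langle\vec H,\nu\rangle+\mathcal E .$$
Write $D_\tau$ for the time derivative in this parametrization. Then $D_\tau\nu=-\nabla W$, and the point $x+v\nu$ has velocity
$$\tfrac12(x+v\nu)+\big(W+D_\tau v-\tfrac12v\big)\nu-v\nabla W .$$
Pair this with the normal $\nu-(I+vA)^{-1}\nabla v$ of the graph, and expand the mean curvature. We find that the graph of $v$ is a rescaled flow exactly when
$$\mathcal Pv=-\mathcal E,\qquad
\mathcal P=D_\tau-\Delta-|A|^2-\tfrac12-a^{ij}\nabla^2_{ij}-b^i\nabla_i-c. \tag{2.1}$$
The coefficients depend on $v$ and $\nabla v$, and we regard $\mathcal P$ as a linear operator. If $\bar\rho=\min(\rho_{N_\tau},1)$ and $|\nabla\mathcal E|\le1$, then
$$|a|+\bar\rho|b|+\bar\rho^2|c|\le C_n\big(|v|/\bar\rho+|\nabla v|\big) \tag{2.2}$$
whenever the bracket is small. Fix a small $\varepsilon_0=\varepsilon_0(n)$ with $C_n\varepsilon_0\le1/8$.

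### 2.3. Weak flows

Given a bounded smooth domain $\Omega$, consider the Allen–Cahn equation with parameter $\epsilon$. As initial datum take the one-dimensional profile composed with the truncated signed distance to $\partial\Omega$. Normalize the solution $\chi^{\epsilon,\Omega}$ to have phases $0$ and $1$. For fixed $\epsilon$ and $t$, the function $\chi^{\epsilon,\Omega}(\cdot,t)\in L^1_{\rm loc}$ depends continuously on $\Omega$.

We use the following convergence theorem [Il93, To03, TT16]. Suppose $\epsilon_i\to0$ and $\partial\Omega_i\to\partial\Omega$ in $C^2$. Then, along a subsequence:

- the energy measures converge to an integral Brakke flow $\mu_t$ starting from $\partial\Omega$;
- for every $t$, $\chi^{\epsilon_i,\Omega_i}(\cdot,t)\to1_{\Omega(t)}$ in $L^1_{\rm loc}$, where $1_{\Omega(t)}$ is $L^1_{\rm loc}$-continuous in $t$ and $|D1_{\Omega(t)}|\le\mu_t$;
- for almost every $t$, the multiplicity of $\mu_t$ is odd almost everywhere on $\partial^*\Omega(t)$ and even almost everywhere else.

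We call any such limit a *weak flow from $\Omega$*.

Weak flows are unit-regular. Indeed, near a point of Gaussian density one, the sheet present at earlier times separates the two phases, by parity. The phase cannot change away from the support, so this sheet cannot vanish. The tangent flows are therefore static planes, and Brakke's regularity theorem [Br78, KT14] applies.

Call a flow *$\varepsilon$-flat* in a ball $B$ at time $t$ if $\Omega(t)\cap B$ is the part of $B$ below the graph of an $\varepsilon$-Lipschitz function over a hyperplane, and $\mu_t$ is the area measure of this graph in $B$. The graph is allowed to miss $B$.

**Lemma 2.3 (Pseudolocality; see [INS19, Theorem 1.5] and [CY07]).** *For every $\eta>0$ there is $\varepsilon=\varepsilon(n,\eta)\in(0,\eta)$ with the following property. Suppose a weak flow is $\varepsilon$-flat in $B_{s/\varepsilon}(x)$ at time $t_1$. Then for $t_1<t\le t_1+4s^2$ it is smooth and $\eta$-flat in $B_s(x)$ over the same hyperplane. The graph has moved by at most $\eta s$, and $|A|\le\eta(t-t_1)^{-1/2}$.*

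We need the constants to be independent of the flow outside the ball, so we recall the reason. Rescale a sequence of counterexamples with $\varepsilon\to0$ so that the conclusion fails at $t-t_1=1$. By the localized monotonicity formula [Ec04], a subsequence converges to a flow with Gaussian ratios at most one that starts from a plane or from the empty set. Its support stays in that plane, and the plane persists because it separates the phases. Brakke's theorem gives smooth convergence, which is a contradiction.

## 3. Barrier functions

Let $R=R(\tau)$ be a large radius and put $r=\Lambda/R$. The constant $\Lambda=\Lambda(n)$ is fixed in Lemma 4.1. We call a flow *graphical* at time $\tau$ if there is a function $v$ on $N_\tau\cap B_{R+2r}$ with
$$|v|/r+|\nabla v|\le\varepsilon_0$$
such that, in $B_{R+r}$, the rescaled flow is smooth and equals the graph of $v$ with multiplicity one. We also require the rescaled phase $\Omega_\tau$ to lie on the side corresponding to $U_\tau$.

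Fix a model of order $\lambda_*$ and $0<\lambda<\lambda_*$. After increasing $\lambda$ slightly, we may assume that it is not an eigenvalue of $-L$. Unless stated otherwise,
$$R(\tau)=\sqrt{24\lambda\tau}.$$
By Definition 1.2, for large $\tau$ we have $\rho_{N_\tau}\ge10r$ in $B_{5R}$, and the area of $N_\tau\cap B_s$ is at most $C(1+s)^{n+2}$ for $s\le2R$. Our barriers are
$$\psi_1=e^{-\lambda\tau+|x|^2/32},\qquad \psi_2=\varepsilon_0\,r\,e^{(|x|^2-R^2)/16}.$$
The choice of $R$ gives
$$\psi_1\le e^{-\lambda\tau/4}\ \text{ in }B_R,\qquad
\psi_2\le e^{-3\lambda\tau/2+|x|^2/16},\qquad
\psi_2\le\psi_1\le e^{-\lambda\tau/2}\ \text{ in }B_{4\sqrt{\lambda\tau}}. \tag{3.1}$$

**Lemma 3.1.** *There is $R_1$, depending only on the model and $\lambda$, such that $\mathcal P\psi_i\ge\psi_i$ on $\{R_1\le|x|\le R\}$ for $i=1,2$ and every graphical flow.*

*Proof.* By Definition 1.2(2) and (2.2), we have $|a|\le1/8$, $|W|+|A|+|b|=o(|x|)$, and $|c|=o(|x|^2)$. Also $D_\tau|x|^2=|x|^2+2W\langle x,\nu\rangle$. Therefore
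$$e^{-\beta|x|^2}\,\mathcal Pe^{\beta|x|^2}\ge\big(\beta-5\beta^2-o(1)\big)|x|^2 .$$
The leading coefficient is positive for $\beta=1/32$ and $\beta=1/16$. The time-dependent factors in $\psi_1$ and $\psi_2$ contribute only bounded terms. ∎

Let $E$ be the sum of the eigenspaces of $-L$ with eigenvalue less than $\lambda$. Let $\Pi$ be the orthogonal projection onto $E$, and let $\mathbb B$ be the closed unit ball of $E$. By Lemmas 2.1 and 2.2, we can choose a linear extension $p\mapsto\hat p$ from $E$ to $C^\infty(\mathbb R^{n+1})$ such that $\hat p$ and its derivatives are $O(e^{\beta|x|^2})$ for all $\beta>0$.

A bounded smooth domain at rescaled time $\tau_0$ is *admissible with parameter $p\in\mathbb B$* if, in $B_{2R(\tau_0)}$, it is obtained from $U_{\tau_0}$ by moving the boundary to the graph of a function $v_0$ with
$$\|v_0-e^{-\lambda\tau_0}\hat p\|_{C^1}<e^{-2\lambda\tau_0}. \tag{3.2}$$

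For large $\tau_0$ there is a smooth family of such domains $\Omega^p$, $p\in\mathbb B$. To construct it, intersect $U_{\tau_0}$ with a ball of radius between $4R$ and $5R$ whose boundary is transverse to $N_{\tau_0}$, and round the corners. Then move the boundary by $e^{-\lambda\tau_0}\hat p$, cut off between the radii $5R/2$ and $3R$. This function is $e^{-(\lambda-o(1))\tau_0}$ in $C^2$, so the result is embedded.

**Proposition 3.2.** *There is $C_0\ge1$ such that the following holds for large $\tau_0$. Suppose a flow with admissible initial domain is graphical on $[\tau_0,\tau']$, and that for some $C_*\ge C_0$,*
$$|v|\le C_*e^{-\lambda\tau}\quad\text{in }\overline B_{R_1},\qquad \tau_0\le\tau\le\tau'. \tag{3.3}$$
*Then, for these times,*
$$|v|\le C_*\psi_1+\psi_2\quad\text{in }B_R. \tag{3.4}$$

*Proof.* The inequality holds at time $\tau_0$ by (3.2), in $\overline B_{R_1}$ by (3.3), and on $\partial B_R$ because $\psi_2=\varepsilon_0r$ there. In the remaining region,
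$$\mathcal P(C_*\psi_1+\psi_2)\ge\psi_1\ge|\mathcal E|.$$
The maximum principle applied to $\pm v$ finishes the proof. ∎

## 4. Interior estimates

We first show that the exterior cannot invade the graphical region. The next lemma is local, and $N_\tau$ need not converge.

**Lemma 4.1.** *There are positive constants $\Lambda,\varepsilon_1,s_0,R_0$, depending only on $n$, with the following property. Let $R\colon[a,b]\to[R_0,\infty)$ satisfy $0\le R'\le1$. Suppose that:*

- *$\rho_{N_\tau}\ge10r$ and $|\mathcal E|+|\nabla\mathcal E|\le1$ in $B_{2R}$;*
- *at time $a$, the flow is a graph over $N_a$ in $B_{2R}$ with $|v|/r+|\nabla v|\le\varepsilon_1$;*
- *the flow is graphical on $[a,\tau']$, with $|v|\le R^{-2}+\psi_2$ in $B_R$.*

*Then the flow is graphical at every time $\tau\in[a,b]$ with $\tau-s_0r(\tau)^2\le\tau'$.*

*Proof.* We follow points along the dilation $\partial_\tau x=x/2$, which amounts to working with the unrescaled flow. In this frame $N_\tau$ has speed at most $C/r$, and its normal turns at a rate at most $C/r^2$. Choose $\eta\ll\varepsilon_0$, take $\varepsilon=\varepsilon(n,\eta)$ from Lemma 2.3, choose $\varepsilon_1\ll\varepsilon$, and put $s_0=(\varepsilon\varepsilon_1)^2$.

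Suppose that at some time $\sigma$,
$$|v|/r+|\nabla v|\le\varepsilon_1\quad\text{in }B_r(x'). \tag{4.1}$$
Then the flow is $\varepsilon$-flat in each ball of radius $\varepsilon_1r$ centered in $B_{r/2}(x')$. Apply Lemma 2.3 in these balls with $s=\sqrt{s_0}\,r$. Up to time $\sigma+2s_0r^2$, the flow remains a single smooth sheet near the trajectory of $x'$. It moves by at most $C\eta s$ and turns by at most $C\eta$. Meanwhile $N_\tau$ moves by at most $Cs_0r$ and turns by at most $Cs_0$. So near this trajectory the flow remains a graph with $|v|/r+|\nabla v|\le\varepsilon_0$.

Now let $x\in B_{R+2r}$ at time $\tau$. If $\tau\le a+2s_0r^2$, we use this observation with $\sigma=a$. Otherwise take $\sigma=\tau-s_0r^2$ and $x'=e^{-s_0r^2/2}x$. Since $Rr=\Lambda$, for large $\Lambda$ and $R_0$ we have
$$|x'|\le R(\sigma)-\tfrac14\Lambda s_0r .$$
On $B_{2r}(x')$ at time $\sigma$, the hypothesis therefore gives
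$$|v|/r\le(\Lambda R)^{-1}+e^{-\Lambda^2s_0/128}.$$

The backward trajectories of this ball stay in the graphical region for a time $s_0r^2$. Hence [EH91] bounds the curvature of the flow on $B_{3r/2}(x')$ by $C/(\sqrt{s_0}\,r)$. Interpolation gives (4.1) once $\Lambda$ is large in terms of $s_0$ and $\varepsilon_1$. ∎

Next we measure the low modes in a way that makes sense for every flow. Define $\pi(\tau)\in E$ by
$$\langle\pi(\tau),\phi\rangle_{L^2_W}
=e^{\lambda\tau}\int_{B_{R(\tau)-1}}(1_{\Omega_\tau}-1_{U_\tau})\,\hat\phi\,e^{-|x|^2/4}\,dx,\qquad\phi\in E. \tag{4.2}$$
For an admissible initial domain with parameter $p$, put
$$\pi_0=p,\qquad \pi_j=\pi(\tau_0+j)\ \ (j\ge1),\qquad S=e^{L+\lambda}|_E .$$
Note that $\|S^{-1}\|<1$.

**Lemma 4.2.** *Consider flows with admissible initial domains, parameters $p_i$, and initial times $\tau_0^i\to\infty$. Suppose they are graphical on $[\tau_0^i,\tau_i]$ and satisfy (3.3) there with constants $C_i\in[C_0,\tau_0^i]$. Pass to a subsequence such that $\tau_0^i-\tau_i\to s_*\in[-\infty,0]$ and $p_i/C_i\to\bar p$. Then, along a further subsequence,*
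$$w_i(\cdot,s)=C_i^{-1}e^{\lambda\tau_i}v_i(\cdot,\tau_i+s)$$
*converges locally uniformly, including at the finite endpoints, to a function $w$ on $\Sigma$ satisfying*
$$\partial_sw=Lw\quad(s_*<s\le0),\qquad |w|\le e^{-\lambda s+|x|^2/32}.$$
*If $s_*$ is finite, then $w(s_*)=e^{-\lambda s_*}\bar p$. Moreover, $C_i^{-1}\pi(\tau_i+s)\to e^{\lambda s}\,\Pi w(s)$ locally uniformly in $s$.*

*Proof.* By (3.1) and (3.4),
$$|w_i|\le e^{-\lambda s}\big(e^{|x|^2/32}+e^{-\lambda\tau_0^i/2}e^{|x|^2/16}\big). \tag{4.3}$$
On compact sets, equation (2.1) is uniformly parabolic with bounded coefficients. Its normalized right side tends to zero because $\lambda<\lambda_*$. Hölder estimates, which hold up to the initial time by (3.2), give a locally uniform limit.

Since $v_i\to0$, interior estimates show that $a,b,c\to0$ locally uniformly for $s>s_*$. So the limit solves the linear equation.

Finally, compute (4.2) in normal coordinates over $N_\tau$. The limit follows by dominated convergence, using (4.3), the area bound, and the growth of $\hat\phi$. ∎

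The growth bound on $w$ allows us to test its equation against cutoffs of eigenfunctions. Thus $w(s)=e^{(s-s')L}w(s')$ in $L^2_W$ for $s'<s$.

**Proposition 4.3 (Estimates in the box).** *There is $C_*$ such that, for every $\gamma>0$ and all sufficiently large $\tau_0$, the following holds. Suppose a weak flow with admissible initial domain satisfies*
$$\|\pi_l\|\le1\quad\text{for }0\le l\le j .$$
*Then it is graphical on $[\tau_0,\tau_0+j+1]$, it satisfies (3.4) there, and*
$$\|\pi_{j+1}-S\pi_j\|\le\gamma. \tag{4.4}$$

*Proof.* Suppose that no $C_*$ gives the first two conclusions. Then there are counterexamples with constants $C_i\to\infty$, initial times $\tau_0^i\ge C_i$, and indices $j_i$. Each is graphical for a short time, with strict inequality in (3.3).

As long as (3.3) holds, (3.1) and (3.4) give $|v|\le R^{-2}+\psi_2$, so Lemma 4.1 extends the graphical interval. There is therefore a first time $\tau_i\le\tau_0^i+j_i+1$ at which equality occurs in (3.3). The limit from Lemma 4.2 satisfies
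$$\sup_{\Sigma\cap\overline B_{R_1}}|w(\cdot,0)|=1 .$$

If $s_*$ is finite, then $\bar p=0$. Hence $w\equiv0$, a contradiction.

If $s_*=-\infty$, then $[\tau_i-2,\tau_i]$ contains a time $\tau_0^i+l$ with $1\le l\le j_i$. Since $\pi_l/C_i\to0$, the projection $\Pi w$ vanishes at one time, and hence at all times. Let $\lambda_+>\lambda$ be the least eigenvalue of $-L$ on $E^\perp$. Then
$$\|w(0)\|_{L^2_W}\le e^{\lambda_+s}\|w(s)\|_{L^2_W}\le Ce^{(\lambda_+-\lambda)s}\to0\quad\text{as }s\to-\infty .$$
This is again a contradiction, so $C_*$ exists.

Now suppose (4.4) fails along a sequence $\tau_0^i\to\infty$. Apply Lemma 4.2 with $C_i=C_*$ and $\tau_i=\tau_0^i+j_i+1$. We obtain
$$\pi_{j_i+1}\to C_*\Pi w(0),\qquad \pi_{j_i}\to C_*e^{-\lambda}\Pi w(-1),$$
where for $j_i=0$ we use the initial value of $w$. Since $\Pi w(0)=e^L\Pi w(-1)$, the left side of (4.4) tends to zero, a contradiction. ∎

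## 5. Box argument

We use a discrete form of the box argument, based on the Lyapunov–Perron formula. It does not require a continuous exit time.

**Lemma 5.1.** *Put $\gamma=(1-\|S^{-1}\|)/2$. Let $\pi_0,\dots,\pi_J\colon\mathbb B\to E$ be continuous, with $\pi_0(p)=p$. Suppose that*
$$\|\pi_{j+1}(p)-S\pi_j(p)\|\le2\gamma$$
*whenever $j<J$ and $\|\pi_l(p)\|\le1$ for all $l\le j$. Then some $p\in\mathbb B$ satisfies $\|\pi_j(p)\|\le1$ for all $j\le J$.*

*Proof.* Let $\zeta_j(p)$ be the point of the closed ball of radius $2\gamma$ that is nearest to $\pi_{j+1}(p)-S\pi_j(p)$. Since $2\gamma\sum_{l\ge1}\|S^{-1}\|^l\le1$, Brouwer's theorem gives $p\in\mathbb B$ with
$$p=-\sum_{l=0}^{J-1}S^{-l-1}\zeta_l(p).$$
We claim that $\pi_j(p)=-\sum_{l=j}^{J-1}S^{j-l-1}\zeta_l(p)$ for every $j\le J$. This formula implies $\|\pi_j(p)\|\le1$. If it holds up to $j<J$, the hypothesis gives $\zeta_j(p)=\pi_{j+1}(p)-S\pi_j(p)$, which yields the formula for $j+1$. ∎

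*Proof of Theorem 1.3.* Fix $\gamma$ as in Lemma 5.1 and $\tau_0$ as in Proposition 4.3. Let $\Omega^p$ be any $C^2$-continuous family of admissible domains. Run the Allen–Cahn equation from $e^{-\tau_0/2}\Omega^p$ at time $-e^{-\tau_0}$. Set $\pi_0^\epsilon(p)=p$. For $j\geq1$, define $\pi_j^\epsilon(p)$ by (4.2), with the rescaled Allen–Cahn solution in place of $1_{\Omega_\tau}$. These maps are continuous in $p$.

Fix $J$. We claim that the hypothesis of Lemma 5.1 holds for small $\epsilon$. Otherwise it fails for some fixed $j<J$ along sequences $\epsilon_i\to0$ and $p_i\to p$. A subsequence converges to a weak flow from $\Omega^p$ with $\|\pi_l\|\le1$ for $l\le j$ and $\|\pi_{j+1}-S\pi_j\|\ge2\gamma$. This contradicts Proposition 4.3.

We may therefore choose $\epsilon_J\to0$ and $p_J\in\mathbb B$ with $\|\pi^{\epsilon_J}_j(p_J)\|\le1$ for all $j\le J$. A subsequential limit as $J\to\infty$ is a weak flow from some $\Omega^p$ with $\|\pi_j\|\le1$ for every $j$. By Proposition 4.3, it is graphical and satisfies (3.4) for all $\tau\ge\tau_0$. Now (3.1) gives (1.2). ∎

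*Proof of Theorem 1.1.* By Lemma 2.1, we may apply Theorem 1.3 to $N_\tau\equiv\Sigma$. Estimate (1.2) and interior regularity show that $M_\tau\to\Sigma$ locally smoothly with multiplicity one. The origin is singular because $\Sigma$ is not flat.

If $\lambda$ is smaller than the least positive eigenvalue of $-L$, then $\dim E=D$. The proof above applies to every continuous family of admissible domains. By (3.2), this includes every family that is $C^2$-close to the one constructed in Section 3. ∎

## 6. Prescribing the higher order asymptotics

A normal graph over $\Sigma$ is a rescaled flow when
$$\partial_\tau u=Lu+Q(x,u,\nabla u,\nabla^2u).$$
Here $Q$ vanishes to second order in $(u,\nabla u,\nabla^2u)$. Its Taylor coefficients are polynomial expressions in $x$, $A$ and $\nabla A$, so they and their derivatives have polynomial growth.

The semigroup $\mathcal G$ is discrete. Substituting (1.3) and comparing coefficients gives
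$$(\partial_\tau-L-\gamma)P_\gamma=F_\gamma .$$
The right side is a finite sum of products of derivatives of the $P_{\gamma'}$ with $\gamma'<\gamma$. By induction, $F_\gamma\in\mathcal S(\Sigma)[\tau]$. Lemma 2.2 then gives a unique solution $P_\gamma\in\mathcal S(\Sigma)[\tau]$ with the prescribed projection at $\tau=0$.

*Proof of Theorem 1.4.* Let $u_m$ be the part of (1.3) with $\gamma\le m$, and let $\lambda_*$ be the least element of $\mathcal G$ greater than $m$.

On $B_{K\sqrt\tau}$, every element of $\mathcal S(\Sigma)[\tau]$ is bounded by $e^{o(\tau)}$, together with each of its derivatives. Hence $u_m$ and its derivatives decay exponentially there. By Lemma 2.1, the graphs $N_\tau$ of $u_m$ are embedded in these balls and satisfy Definition 1.2(1) and (2).

By Taylor's theorem, the defect and its gradient are at most $e^{-(\lambda_*-o(1))\tau}$. Since this holds for each $K$, the graphs form a model of order $\lambda_*$, provided $\varrho(\tau)/\sqrt\tau$ is chosen to grow slowly enough. Theorem 1.3 with $m<\lambda<\lambda_*$ gives the expansion. The last assertion of the theorem is proved at the end of Section 7. ∎

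## 7. The case of isolated product singularities

Use normal coordinates at $q$, so that the rescaled metric is $g_\tau(x)=g(e^{-\tau/2}x)$. All our hypersurfaces lie in a convex ball about $q$ of radius $O(e^{-\tau_0/4})$. We keep Euclidean normal graphs, and define the defect using the mean curvature vector of $g_\tau$.

On the relevant region, $g_\tau$ tends smoothly and uniformly to the Euclidean metric as $\tau_0\to\infty$. This only adds $o(1)$ to the right side of (2.2), and Lemma 2.3 holds for smooth flows with the same proof. Thus Sections 3 and 4 apply to smooth flows in $(Z,g)$, for as long as they exist.

### 7.1. The model

Write $x=(z,y)$ with $y\in\mathbb R^k$, and put
$$\delta=e^{-\tau/4},\qquad\xi=\delta y .$$
Let $\nu_0$ and $L_0$ be the normal and the linearized operator of $\Sigma_0$. We parametrize $N_\tau$ by
$$(\omega,y)\longmapsto\Big(\sqrt{1+|\xi|^4}\,\big(\omega+u\,\nu_0(\omega)\big),\ y\Big),\qquad\omega\in\Sigma_0. \tag{7.1}$$
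For $u=0$, the unrescaled cross-section over $y$ is $\sqrt{-t+|y|^4}\,\Sigma_0$.

**Lemma 7.1.** *For every integer $d\ge1$ there is a polynomial $u$ in $(\delta,\xi)$, divisible by $\delta$ and with coefficients in $\mathcal S(\Sigma_0)[\tau]$, such that for every $K$,*
$$|\mathcal E|+|\nabla\mathcal E|\le e^{o(\tau)}\,\delta\,(\delta+|\xi|)^d
\quad\text{on }\{|z|\le K\sqrt\tau,\ |\xi|\le K\}. \tag{7.2}$$

*Proof.* Treat $\tau,\delta,\xi$ as independent variables. Then $\partial_y$ becomes $\delta\partial_\xi$, and $\partial_\tau+\frac12y\cdot\partial_y$ becomes
$$\mathcal D=\partial_\tau-\tfrac14\delta\partial_\delta+\tfrac14\xi\cdot\partial_\xi .$$
Both operators preserve total degree in $(\delta,\xi)$ and divisibility by $\delta$.

The metric at $(z,y)$ is $g(\delta^2z,\delta\xi)$. So the defect is a smooth function of $(\omega,\delta,\xi)$, of $\mathcal Du$, and of the $(\omega,y)$-derivatives of $u$ up to order two. It vanishes when $\delta=0$ and $u\equiv0$, because each cross-section is then an exact Euclidean flow. Its linearization in $u$, with coefficients evaluated at $(\delta,\xi)=0$, is
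$$\mathcal D-L_0-\delta^2\Delta_\xi .$$

Consider this operator on homogeneous polynomials of a fixed degree that are divisible by $\delta$. It is triangular with respect to the power of $\delta$, and its diagonal entries have the form $\partial_\tau-L_0-c$. By Lemma 2.2 it is surjective. We can therefore cancel the Taylor series of $\mathcal E$ one degree at a time, through degree $d$. At each stage $\mathcal E$ remains divisible by $\delta$.

On the region in (7.2), the coefficients of $u$ and their derivatives are bounded by $e^{o(\tau)}$, and $u$ itself is exponentially small. Taylor's theorem applied to $\mathcal E/\delta$ and $\nabla\mathcal E/\delta$ gives (7.2). ∎

In particular, $N_\tau$ is a model of order $(d+1)/4$ over $\Sigma$. Since $\Sigma_0$ is closed or asymptotically conical, on the region in (7.2) we have, for large $\tau$,
$$\rho_{N_\tau}\ge c_0(1+|z|+|\xi|^2),\qquad c_0=c_0(\Sigma_0,k)>0. \tag{7.3}$$

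We now fix the constants in order.

- By (2.2) and (7.3), there is $\Gamma\ge1$, independent of $d$, with $|A|^2+\frac12+|c|\le\Gamma-1$ in (2.1).
- Choose $\lambda>100\Gamma$ outside the spectrum of $-L$, and choose $d\ge4\lambda$.
- Choose $\ell$ so large that a hypersurface with regularity scale comparable to $\ell$ satisfies the hypothesis of Lemma 2.3 with $s=1$ and a fixed small $\eta$, with room to spare.
- Finally, take $\tau_0$ large.

Put
$$\mathcal W_\tau=\{|z|<\ell,\ |\xi|<\ell\}.$$

To construct the initial data, take the side of $N_{\tau_0}$ corresponding to a fixed side of $\Sigma_0$, the bounded one if $\Sigma_0$ is closed. Intersect it with $\{|z|<5R(\tau_0),\ |\xi|<3\ell\}$. The faces that meet do so almost orthogonally. By (7.3) we can round the corners so that the regularity scale outside $\mathcal W_{\tau_0}$ is at least $c\ell$, with $c>0$ independent of $\ell$. Perturb by $e^{-\lambda\tau_0}\hat p$ as in Section 3 to obtain $\Omega^p$.

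### 7.2. Regularity away from the singular point

**Proposition 7.2.** *Suppose the flow from $\Omega^p$ is smooth and graphical on $[\tau_0,\tau')$ and satisfies (3.4) there, where $\tau'\le\infty$. Then the curvature of $M_\tau$ is bounded on this interval, independently of $\tau'$. Near each point other than $q$, so is the curvature of the unrescaled flow.*

*Proof.* *Step 1: The flow follows the model in $\mathcal W_\tau$.*

Fix $b<\tau'$ and $y_1\in\mathbb R^k$ with $1\le|y_1|\le\ell e^{b/4}$. Let $y(\tau)=e^{(\tau-b)/2}y_1$. Let $a$ be the time at which $|y(a)|=1$ if this time exceeds $\tau_0+1$, and let $a=\tau_0$ otherwise. Then $|y(a)|\ge e^{-1/2}$, which gives
$$b\le2a+2+4\log\ell\le3a .$$

Translate both $M_\tau$ and $N_\tau$ by $-(0,y(\tau))$. This only changes the center of the rescaling. On $[a,b]$ we use the constant radius $\bar R=\sqrt{\lambda a}$, and we write $\bar\psi_2$ for the corresponding barrier.

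At time $a$, the flow is a graph in $B_{2\bar R}$ with $|v|\le e^{-\lambda a/3}$ and small gradient. If $a=\tau_0$, this holds by construction. Otherwise it follows from (3.1), (3.4) and interior estimates.

In these translated balls, $\delta+|\xi|\le C\bar R\,e^{(\tau-b)/4}$, where $\xi$ still refers to the original coordinates. Since $d\ge4\Gamma$, (7.2) gives
$$|\mathcal E|+|\nabla\mathcal E|\le h(\tau):=e^{-a/5}e^{\Gamma(\tau-b)} .$$

Wherever the flow is graphical, $\mathcal Ph\ge h$. The computation in Lemma 3.1 gives $\mathcal P\bar\psi_2\ge0$ outside a fixed ball. Hence $\mathcal P\bar\psi_2\ge-Ce^{-\lambda a/16}$ throughout $B_{\bar R}$. Because $b-a\le2a$ and $\lambda>100\Gamma$,
$$Ce^{-\lambda a/16}+e^{-\lambda a/3}\le h(a).$$
The maximum principle therefore yields
$$|v|\le2h+\bar\psi_2\le\bar R^{-2}+\bar\psi_2 .$$
By Lemma 4.1, the translated flow stays graphical until time $b$. At that time $|v|\le3e^{-a/5}$ in $B_{\bar R/2}$.

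Points with $|y_1|\le1$ are covered directly by (3.4). Thus, for all $\tau<\tau'$, the flow is a graph over $N_\tau$ within distance $\frac12\sqrt{\lambda\tau_0}$ of $\{z=0,\ |\xi|\le\ell\}$. On this region $|v|\le3e^{-\tau_0/5}$ and $|\nabla v|\le\varepsilon_0$.

Backward dilation preserves the region, and the initial curvature is bounded. Interior estimates [EH91] therefore give $|A|\le C$ within half that distance. By interpolation, $|\nabla v|$ tends to zero there uniformly as $\tau_0\to\infty$.

*Step 2: The exterior.*

Let $X\ne0$ be a point in the unrescaled coordinates. Along the trajectory $e^{\tau/2}X$, the quantities $|z|$ and $|\xi|$ are nondecreasing, and at least one of them tends to infinity. Let $\tau_X\ge\tau_0$ be the first time at which the trajectory is outside $\mathcal W_\tau$.

If $\tau_X<\tau'$, the flow satisfies the hypothesis of Lemma 2.3 at $e^{\tau_X/2}X$, with $s=1$. For $\tau_X>\tau_0$, this follows from Step 1 and (7.3). For $\tau_X=\tau_0$, it follows from the construction of the cap.

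Combine Lemma 2.3 with Step 1, or with the initial curvature bound, for times up to and just after $\tau_X$. We obtain, for the unrescaled flow near $X$,
$$|A|\le C\min\{(-t)^{-1/2},\ e^{\tau_X/2}\}.$$
Since $\tau_X$ is locally bounded for $X\ne0$, both assertions follow. ∎

*Proof of Theorem 1.5.* Let $\mathbb B_0=\mathbb B$. Suppose $\mathbb B_j$ is a closed set of parameters for which the flow is smooth through time $\tau_0+j$ and $\|\pi_l\|\le1$ for $l\le j$.

By Propositions 4.3 and 7.2, these flows are smooth through time $\tau_0+j+1$. Thus $\pi_{j+1}$ is defined and continuous on $\mathbb B_j$, and it satisfies (4.4). Put
$$\mathbb B_{j+1}=\{p\in\mathbb B_j:\|\pi_{j+1}(p)\|\le1\}.$$

Extend each $\pi_{j+1}$ continuously to $\mathbb B$. Lemma 5.1 shows that every $\mathbb B_J$ is nonempty, so these nested compact sets have a common point $p$. The flow from $\Omega^p$ is smooth for all $t<0$, and (3.4) shows that its singularity at $q$ is modeled on $\Sigma$. By Proposition 7.2, it is of Type I and has no other singular point. A translation in time completes the proof. ∎

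*End of the proof of Theorem 1.4.* If $\Sigma$ is closed, the entire initial hypersurface lies in the graphical region. The flow remains there, so it is smooth for $t<0$.

If $\Sigma$ is asymptotically conical, use the cap of Section 7.1 with $k=0$, so that $\mathcal W_\tau=B_\ell$. Theorem 1.3 gives the conclusion of Step 1 above. Step 2 applies equally to weak flows, and shows that the flow is smooth for $t<0$. ∎

## Appendix A. Separation of the sheets of a shrinker

We prove Lemma 2.1. In view of the curvature bounds in Section 2.1, it suffices to exclude nearby sheets.

Fix $\Lambda\ge1$. Choose $R_2$ so large that, for $|x|\ge R_2$, we have $|A|\le|x|/(1000\Lambda)$ within distance $10\Lambda/|x|$ of $x$. Call $(x,x')\in\Sigma\times\Sigma$ a *close pair* if
$$|x|\ge R_2,\qquad|x-x'|\le\Lambda/|x|,\qquad d_\Sigma(x,x')\ge2\Lambda/|x| .$$
By the curvature bound, every close pair in fact has $d_\Sigma(x,x')>3\Lambda/|x|$. Since $\Sigma$ is properly embedded, there is $R_3$ such that $|x-x'|>\Lambda/R_3$ for all close pairs with $|x|=R_2$.

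For $\sigma>0$, consider the radial function
$$\zeta(x)=\frac{\Lambda}{|x|+R_3}-\sigma|x|^2 .$$
We claim that $|x-x'|\ge\zeta(x)$ for every close pair.

Otherwise $|x-x'|-\zeta(x)$ attains a negative minimum over close pairs, at a pair with $|x|>R_2$ and $0<|x-x'|<\Lambda/|x|$. Let $d$ be the distance to the sheet through $x'$. It is smooth near $x$, and the restriction of $d-\zeta$ to $\Sigma$ has a local minimum at $x$. Hence, at $x$,
$$\nabla d=\nabla\zeta,\qquad\mathcal L(d-\zeta)\ge0 . \tag{A.1}$$

For an ambient function $f$, the shrinker equation gives
$$\mathcal Lf=\operatorname{tr}_{T\Sigma}D^2f-\tfrac12\langle x,Df\rangle .$$
Let $\kappa_i$ be the principal curvatures at $x'$ with respect to the normal $Dd(x)$. Then
$$\operatorname{tr}D^2d(x)=\sum_i\frac{\kappa_i}{1+d\kappa_i}\le\sum_i\kappa_i=\tfrac12\langle x',Dd\rangle\le\tfrac12\langle x,Dd\rangle .$$
Since $D^2d$ annihilates $Dd$, it follows that
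$$\mathcal Ld\le|D^2d(\nu,\nu)|\le|x|\,|\nabla d|^2\le|x|\,|\zeta'|^2 .$$

On the other hand, $\zeta'<0$ and $|D^2\zeta|\le C_n|\zeta'|/|x|$. So $\mathcal L\zeta\ge\frac14|x||\zeta'|$ if $R_2$ is large. Also $\zeta(x)>0$, which gives $|\zeta'|\le3\Lambda/|x|^2<1/4$. Therefore $\mathcal L(d-\zeta)<0$, contradicting (A.1).

Letting $\sigma\to0$, we find that close pairs with $|x|\ge R_3$ satisfy $|x-x'|\ge\Lambda/(2|x|)$. Thus $\Sigma\cap B_{\Lambda/(2|x|)}(x)$ is a single graph for all large $|x|$. Since $\Lambda$ was arbitrary, the lemma follows. ∎
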